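\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}
\title[Existence of spiral waves in excitable media]{Existence of spiral waves for two-dimensional excitable reaction-diffusion systems}
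\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove that a FitzHugh--Nagumo type reaction--diffusion system with excitable kinetics has rigidly rotating spiral waves on the whole plane. These waves have amplitude of order one, rotate around a free core, and converge to a periodic wave train far from the core. They exist with any prescribed number of arms, provided that the transition layers are thin and the excitability is above the threshold given by the critical finger. We first construct spirals for the limiting reaction--interface system by a degree argument. We then glue a transition layer along the unbounded interface. No nondegeneracy hypothesis and no numerical computation is used.
\end{abstract}

\maketitle

\section{Introduction}

Rotating spirals are among the most familiar patterns of excitable media. They are seen in the Belousov--Zhabotinsky reaction and in cardiac tissue, where they sustain activity in a medium that would otherwise return to rest. Two-component reaction-diffusion systems reproduce them readily, and their shape and frequency have been described by matched asymptotics (see, e.g., \cite{Bernoff,HK,Karma,PS,TK}). Existence proofs, however, have been given for oscillatory media: for $\lambda$--$\om$ systems \cite{CNR,KH}, and near a Hopf bifurcation of the kinetics \cite{Scheel}. The general theory of Sandstede and Scheel \cite{SS} takes the existence of a spiral wave as a hypothesis; see \cite[Section 12]{SS} for the state of the question. We know of no existence proof for a reaction-diffusion system on the plane with excitable kinetics. The purpose of this paper is to give one.

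More precisely, we study the system proposed by Chen, Kohsaka and Ninomiya \cite{CKN},
\begin{equation}\label{RD}
\begin{cases}
u_t=\Delta u+\ep^{-2}\big(f_\ep(u)-\ep\beta v\big),\\
v_t=g(u,v):=g_1u-h(v),
\end{cases}
\qquad x\in\R^2,
\end{equation}
where
\[
f_\ep(u):=u(1-u)\Big(u-\frac12+\ep\alpha\Big),\qquad h(v):=\frac{g_2v}{g_3v+g_4}.
\]
Here $\alpha,\beta,g_1,g_2,g_4>0$, $g_3\ge0$, and $\ep>0$ is small. The standing assumption of \cite{CKN,CNW} is
\begin{itemize}
\item[{\bf(A)}] $g_1g_3>2g_2$.
\end{itemize}
Under {\bf(A)} the kinetics is excitable: for small $\ep$, the origin is its only equilibrium with $g_3v+g_4>0$, and it is stable. We also allow $g_3=0$, which gives the classical FitzHugh--Nagumo equations. As $\ep\to0$, \eqref{RD} formally reduces to the reaction--interface system
\begin{equation}\label{RI}
\begin{cases}
V=a-bv-\kappa&\text{on }\p\Omega(t),\\
v_t=g(\one_{\Omega(t)},v)&\text{in }\R^2,
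\end{cases}
\qquad a:=\sqrt2\,\alpha,\quad b:=6\sqrt2\,\beta.
\end{equation}
Here $\Omega(t)$ is the excited region, and $V$ and $\kappa$ are the outer normal velocity and the curvature of its boundary.

In one space dimension, Chen, Ninomiya and Wu proved that \eqref{RI} is globally well-posed \cite{CNW} and studied its dynamics \cite{CNW2}. In the plane, traveling spots and traveling curved waves were obtained in \cite{CKN,NW}. Spirals have been constructed rigorously for simpler interface models. One class consists of a single curve moving by curvature and a given force \cite{FIM,GNOT,LS}. The closest result to ours is that of Chen, Guo and Ninomiya \cite{CGN} on the wave front interaction model. That model has both a front and a back, but the front is assumed to enter a fully recovered medium. In \eqref{RI} each turn of a spiral runs into the refractory tail of the preceding turn, so the front and the back cannot be found one after the other. This free boundary problem goes back to Pelc\'e and Sun \cite{PS}. According to the formal theory \cite{Karma,HK}, spirals appear at the excitability at which a half-infinite wave, the \emph{critical finger}, translates at the speed of the planar pulse.

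We prove that, everywhere above this threshold, both \eqref{RI} and \eqref{RD} have spiral waves under {\bf(A)}. The passage from \eqref{RI} to \eqref{RD} does not follow from singular limit theorems such as \cite{AHM}, which concern bounded time intervals. We use a Lyapunov--Schmidt reduction around the interface, with linear estimates proved by blow-up, in the spirit of the constructions for the Allen--Cahn equation in \cite{PR,DKW}. Three difficulties are specific to spirals. The rotation term has unbounded coefficients, the limiting inhibitor is only H\"older continuous at the edge of the core, and the limiting spiral is not known to be nondegenerate. We deal with the first by blowing up in the laboratory frame. For the other two, we drop the usual orthogonality condition and feed the trace of the correction back into the interface equation as a forcing term. The reduction then takes place in spaces of bounded continuous functions, and it can be closed by degree theory.

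Section~\ref{sec:results} gives the definitions and the main results. Section~\ref{sec:interface} treats the interface problem with a small forcing. In Section~\ref{sec:RD} we construct the spiral waves of \eqref{RD} and determine their far field. Three elementary lemmas are proved in the Appendix.

\section{Main results}\label{sec:results}

We first define the threshold. Let $G$ solve $G'=g_1-h(G)$, $G(0)=0$. The \emph{finger problem} is
\begin{equation}\label{finger}
\begin{cases}
X_1'=1-S_1,\quad X_2'=F(T)-1-S_2,\quad T'=\dfrac{X_2}{S_2}-\dfrac{X_1}{S_1},\qquad \sigma>0,\\[1mm]
(X_1,X_2,T)(0)=(-1,1,0),
\end{cases}
\end{equation}
where $S_i:=\sqrt{1-X_i^2}$ and $F(T):=(b/a)\,G(T/a^2)$. In scaled variables, it describes an excited region with a tip that translates with speed $a$ into the rest state. Here $T$ is the width of the region at distance $\sigma$ from the tip. We say that the finger \emph{narrows} if $X_1(\sigma_1)=X_2(\sigma_1)$ for some $\sigma_1>0$, with $|X_1|,|X_2|<1$ on $(0,\sigma_1]$.

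\begin{lemma}\label{lem:threshold}
There is $a_c=a_c(b,g)\in(0,\infty)$ such that the finger narrows if and only if $a>a_c$. In that case $F(T)<2$ on $[0,\sigma_1]$ and $X_2'(\sigma_1)<X_1'(\sigma_1)$ for the least such $\sigma_1$. Moreover $a_c^3\le bg_1/B_c$, where $B_c\in(0,\infty)$ is the supremum of those $B$ for which the finger with $F(T)=BT$ narrows.
\end{lemma}

The number $B_c$ is the critical finger constant of \cite{Karma,HK}. Its numerical value, which we do not use, is $0.535$. Throughout the paper we assume:
\begin{itemize}
\item[{\bf(H1)}] (Recovery) $2h(a/b)<g_1$.
\item[{\bf(H2)}] (Excitability) $a>a_c$.
\end{itemize}
Note that {\bf(A)} implies {\bf(H1)} for all $a$ and $b$.

Let $(r,\theta)$ be polar coordinates and let $\cR_s$ be the rotation by the angle $s$. We fix an integer $m\ge1$.

\begin{definition}\label{def:interface}
(i) An \emph{$m$-armed spiral domain} is a set with $C^2$ boundary of the form
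\begin{equation}\label{Omega}
\Omega=\bigcup_{j=1}^{m}\cR_{2\pi j/m}\{(r,\theta)\mid r>r_0,\ \theta_2(r)<\theta<\theta_1(r)\},
\end{equation}
where $r_0>0$, $\theta_i\in C([r_0,\infty))\cap C^2((r_0,\infty))$, $\theta_i(r_0)=0$, $\theta_i(\infty)=-\infty$, and $0<\theta_1-\theta_2<2\pi/m$ for $r>r_0$. The curves $\theta=\theta_1(r)$ and $\theta=\theta_2(r)$ are the \emph{front} and the \emph{back}. They meet at the \emph{tip}.

(ii) An \emph{$m$-armed spiral of \eqref{RI}} consists of such a domain, a number $\om>0$ and a bounded continuous function $v$ such that $(\cR_{\om t}\Omega,\,v(\cR_{-\om t}x))$ solves \eqref{RI}. The second equation is understood in integrated form for each $x$.
\end{definition}

For \eqref{RD} we adopt the notion used in \cite{SS}.

\begin{definition}\label{def:spiral}
An \emph{$m$-armed Archimedean spiral wave of \eqref{RD}} is a bounded smooth solution $(u,v)(r,\theta-\om t)$ on $\R^2\times\R$, with $\om>0$, that has the following property. There are $k>0$, a wave train solution $(u_\infty,v_\infty)(kx_1-\om t)$ of \eqref{RD} whose profile has least period $2\pi/m$, and a $C^1$ function $\vartheta$ such that
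\[
\sup_\theta\big|(u,v)(r,\theta)-(u_\infty,v_\infty)(\theta+\vartheta(r))\big|\to0,\qquad \vartheta'(r)\to k\qquad\text{as }r\to\infty.
\]
\end{definition}

Set $q(z):=(1+e^{z/\sqrt2})^{-1}$. Our main results are the following two theorems.

\begin{theorem}\label{thm:interface}
Assume {\bf(H1)} and {\bf(H2)}. Then \eqref{RI} has an $m$-armed spiral for every $m\ge1$. Its angular width $\theta_1-\theta_2$ is strictly increasing, and $\theta_1',\theta_2'\to-\om/c_*$ as $r\to\infty$, where $c_*\in(0,a)$ is determined by
\begin{equation}\label{dispersion}
\frac{2\pi}{m\om}=\int_{(a-c_*)/b}^{(a+c_*)/b}\Big(\frac1{g_1-h(v)}+\frac1{h(v)}\Big)dv.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:RD}
Assume {\bf(H1)} and {\bf(H2)}. For every $m\ge1$ there is $\ep_0>0$ such that, for $0<\ep<\ep_0$, system \eqref{RD} has an $m$-armed Archimedean spiral wave $(u^\ep,v^\ep)(r,\theta-\om^\ep t)$. Moreover, the following hold.
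\begin{itemize}
\item[(i)] There is an $m$-armed spiral domain $\Omega^\ep$, with signed distance function $d$ (negative in $\Omega^\ep$), such that $\|u^\ep-q(d/\ep)\|_{L^\infty(\R^2)}=O(\ep)$. The set $\{u^\ep=1/2\}$ consists of $m$ smooth curves at distance $O(\ep^2)$ from $\p\Omega^\ep$.
\item[(ii)] Every sequence $\ep\to0$ has a subsequence along which, for some spiral $(\Omega,\om,v)$ as in Theorem~\ref{thm:interface}, we have $\om^\ep\to\om$, the wave numbers tend to $\om/c_*$, $v^\ep\to v$ locally uniformly in $\R^2$, and $u^\ep\to\one_\Omega$ locally uniformly in $\R^2\setminus\p\Omega$.
\end{itemize}
\end{theorem}

\begin{remark}
Take $g_3=0$, $g_2=\gamma$ and $\beta=g_1=g_4=1$. After rescaling, Theorem~\ref{thm:RD} gives spiral waves of the FitzHugh--Nagumo equations
\[
u_t=\Delta u+u(1-u)\big(u-\tfrac12+\ep\alpha\big)-w,\qquad w_t=\ep^3u-\ep^2\gamma w
\]
whenever $\alpha^3>3/B_c$, $0<\gamma<3/\alpha$ and $\ep$ is small. In this case, unlike under {\bf(A)}, the kinetics has a second stable state near $u=1$.
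\end{remark}

\begin{remark}
We make no claim about uniqueness or stability, or about nonexistence for $a\le a_c$. The regime in which the middle zero of the cubic stays away from $1/2$ as $\ep\to0$ has a different core (see \cite{HK}) and is not covered.
\end{remark}

\section{Spirals of the reaction-interface system}\label{sec:interface}

This section has two subsections. In the first, we reduce \eqref{RI}, with a forcing term added, to a system of ordinary differential equations. In the second, we solve this system by shooting in $(\om,r_0)$ and prove Theorem~\ref{thm:interface}.

\subsection{The equations for the front and the back}

Put $v_*:=a/b$. By {\bf(H1)} and the concavity of $h$,
\begin{equation}\label{concave}
h(v)+h(2v_*-v)<g_1\qquad\text{for }0\le v\le2v_*.
\end{equation}
From now on we modify $h$ outside a neighborhood of $[0,2v_*]$ so that $h$ is smooth on $\R$, affine near $\pm\infty$, and $h'>0$. The $v$-components of the spirals we construct take values in this neighborhood, so the modification is harmless.

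For a bounded $\tau$-periodic input $I(t)$, the equation $v'=g_1I-h(v)$ has a unique $\tau$-periodic solution. For two inputs,
\begin{equation}\label{L1}
\|v-\bar v\|_{L^\infty}\le C\|I-\bar I\|_{L^1(0,\tau)},
\end{equation}
with $C$ uniform for $\tau$ bounded away from zero. Let $0<\om\le2a^2$ and $\tau:=2\pi/(m\om)$. For $T\in[0,\tau]$, let $v$ be the periodic solution with $I=1$ on $(0,T)$ and $I=0$ on $(T,\tau)$. Define
\[
c_1(T):=a-bv(0),\qquad c_2(T):=bv(T)-a.
\]
These are the speeds of a flat front and a flat back at a point that is excited for a time $T$ in each period. They are smooth in $(T,\om)$.

\begin{lemma}\label{lem:kinetics}
We have $c_1(0)=-c_2(0)=a$ and $-C\le c_1'<0<c_2'\le C$, with $C$ independent of $\om$. There is a unique $T_*=T_*(\om)$ with $c_1(T_*)=c_2(T_*)$, and the common value is the number $c_*$ in \eqref{dispersion}. Moreover $\om T_*<\pi$, and $c_*\to a$ as $\om\to0$.
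\end{lemma}

\begin{proof}
The function $y_T:=\p v/\p T$ is the periodic solution of $y'=-h'(v)y+g_1\delta_T$, where $\delta_T$ is the periodic Dirac mass at $T$. It is positive and bounded. Since $0\le h(v)\le g_1$, the first claim follows from
\begin{equation}\label{cprime}
c_1'(T)=-b\,y_T(0),\qquad c_2'(T)=b\,(y_T+v')(T^-).
\end{equation}
The equality $c_1=c_2=c$ means $v(0)=v_*-c/b$ and $v(T)=v_*+c/b$. The two terms in \eqref{dispersion} are then $T$ and $\tau-T$. Their sum increases from $0$ to $\infty$ as $c$ runs over $(0,a)$. By \eqref{concave} the first term is smaller than the second, so $T_*<\tau/2$.
\end{proof}

By \eqref{concave} we have $c_2(\tau)-c_1(\tau)>2a$. Hence there is $T^\sharp\in(T_*,\tau)$ at which $c_2-c_1=\min\{c_*/2,a-c_*\}$. We keep $c_1,c_2$ on $[0,T^\sharp]$ and extend them continuously to $\R$ by constants. Then $|c_i|\le a$ and $c_1\ge2c_*-a$. Consequently,
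\begin{equation}\label{smallomega}
c_1\to a,\qquad c_2\to\min\{bG(T)-a,\,a\}\qquad\text{as }\om\to0,\text{ uniformly in }T\ge0.
\end{equation}

Let $\Omega$ be as in \eqref{Omega} and rotate it with angular velocity $\om$. A point at radius $r$ is excited for the time $T(r):=(\theta_1-\theta_2)/\om$ in each period. Set
\[
P_i:=\frac{r}{\sqrt{1+r^2\theta_i'^2}},\qquad Q_i:=-r\theta_i'P_i,\qquad\text{so that}\quad P_i=\sqrt{r^2-Q_i^2},\quad \theta_i'=-\frac{Q_i}{rP_i}.
\]
The outer normal is $\nu=\pm(Q_ie_r+P_ie_\theta)/r$, with $+$ on the front and $-$ on the back. Thus $V=\pm\om P_i$ and $\kappa=\operatorname{div}\nu=\pm Q_i'/r$. We consider the forced equation
\begin{equation}\label{forced}
V=a-bv-\kappa+e\qquad\text{on }\p\Omega,
\end{equation}
where $e=E_1$ on the fronts and $e=-E_2$ on the backs. As long as $T\le T^\sharp$, it reads
\begin{equation}\label{ODE}
\begin{cases}
Q_i'=r\big(c_i(T)-\om P_i+E_i\big)\quad(i=1,2),\qquad \om rT'=\dfrac{Q_2}{P_2}-\dfrac{Q_1}{P_1},\\[1mm]
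(Q_1,Q_2,T)(r_0)=(-r_0,r_0,0).
\end{cases}
\end{equation}
We regard $E=(E_1,E_2)$ as a function of $\sigma:=(r^2-r_0^2)/(2r_0)$. It ranges over
\[
\cK:=\{E\in C([0,\infty);\R^2)\mid E_1(0)=-E_2(0),\ \|E\|_\infty:=\max_i\sup|E_i|\le\delta\},
\]
with the topology of locally uniform convergence. The number $\delta\le a/4$ is chosen later.

System \eqref{ODE} is singular at the tip. With $X_i:=Q_i/r_0$, $c_0:=\om r_0$ and $\lambda:=1/r_0$, it becomes
\begin{equation}\label{tip}
\frac{dX_i}{d\sigma}=c_i(T)-c_0S_i+E_i,\quad
\frac{dT}{d\sigma}=\frac{X_2/S_2-X_1/S_1}{c_0(1+2\lambda\sigma)},\quad S_i:=\sqrt{1+2\lambda\sigma-X_i^2},
\end{equation}
with initial value $(-1,1,0)$. The case $\lambda=0$, $E=0$, $c_0=c_1=a$, $c_2=bG-a$ is \eqref{finger}, after $\sigma$ and $T$ are multiplied by $a$ and $a^2$.

\begin{lemma}\label{lem:tip}
Let $0\le\lambda\le C_1$, $C_1^{-1}\le c_0\le C_1$ and $\|E\|_\infty\le a/4$. Let $c_1,c_2$ be any functions with Lipschitz constant at most $C_1$ and $c_1(0)=-c_2(0)=a$. There are $\sigma_0,C>0$, depending only on $a$ and $C_1$, such that \eqref{tip} has a unique solution on $[0,\sigma_0]$. On this interval
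\[
\tfrac12\le|X_i|\le1,\qquad \tfrac{d}{d\sigma}X_1\ge \tfrac a2,\qquad \tfrac{d}{d\sigma}X_2\le-\tfrac a2,\qquad C^{-1}\sqrt\sigma\le S_i,\,T\le C\sqrt\sigma.
\]
The solution depends continuously on $\lambda$, $c_0$, and on $c_1,c_2,E$ under locally uniform convergence.
\end{lemma}

The proof is given in the Appendix.

\subsection{The shooting argument}

Write $\xi:=(\om,r_0)$. The goal of this subsection is the following result.

\begin{proposition}\label{prop:shoot}
There are positive constants $\delta,C,R_1$, an open set $\cN\Subset(0,2a^2)\times(0,\infty)$ and a continuous map $\cM:\cK\times\overline\cN\to\R^2$ with the following properties.
\begin{itemize}
\item[(i)] $\cM\ne0$ on $\cK\times\p\cN$, and $\deg(\cM(0,\cdot),\cN,0)=\pm1$.
\item[(ii)] For $(E,\xi)$ in $\Sigma:=\cM^{-1}(0)$, problem \eqref{ODE} has a solution on $[r_0,\infty)$. It depends continuously on $(E,\xi)$, locally uniformly in $\sigma$, and satisfies
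\begin{gather}
C^{-1}\min\{1,\sqrt{r-r_0}\}\le P_i,\,T,\qquad P_i\le C,\qquad T<T^\sharp,\qquad Q_i\ge \frac r2\ \text{ for }r\ge R_1,\label{bounds}\\
\limsup_{r\to\infty}\big(|\om P_i-c_*|+|T-T_*|\big)\le C\|E\|_\infty.\label{limits}
\end{gather}
If $E=0$, then $T$ is strictly increasing.
\end{itemize}
\end{proposition}

To make every trajectory global, we replace $P_i$ in \eqref{ODE} by $p(r,Q_i)$, where
\[
p(r,Q):=\max\Big\{\sqrt{(r^2-Q^2)^+},\ \tfrac12\min\big\{\sqrt{r^2-r_0^2},\,\mu\big\}\Big\},
\]
$s^+:=\max\{s,0\}$, and $\mu\in(0,1]$ is fixed below. We call the truncation \emph{inactive} where the first entry is strictly the larger one. This is so when $|Q|\le r_0<r$, so Lemma~\ref{lem:tip} applies near the tip. For $r>r_0$, the function $p\le r$ is positive, locally Lipschitz and nonincreasing in $|Q|$. Hence the truncated problem has a unique solution on $[r_0,\infty)$, continuous in $(E,\xi)$. We measure its failure to match a flat outgoing wave by
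\[
M=(M_1,M_2),\qquad M_i(r):=c_i(T(r))-\om\,p(r,Q_i(r)^+).
\]
We prepare three lemmas, all for $E=0$.

\begin{lemma}\label{lem:cones}
{\rm(i)} If $Q_2\ge Q_1$ and $T\ge T_*$ at some $r_1>r_0$, then for $r>r_1$ the function $T$ is increasing and $M_2-M_1\ge c_2-c_1>0$. If $Q_2\le Q_1$ and $T\le T_*$ at $r_1$, then for $r>r_1$ the function $T$ is decreasing and $M_2-M_1\le c_2-c_1<0$.

{\rm(ii)} Let $0<c\le\om r_1$. If $Q_1(r_1)\le\sqrt{r_1^2-c^2/\om^2}$ and $c_1(T)\le c$ on $[r_1,r_2]$, then $M_1<c_1-c$ on $(r_1,r_2]$.
\end{lemma}

\begin{proof}
(i) The map $Q\mapsto Q/p(r,Q)$ is strictly increasing, and $c_2-c_1$ has the sign of $T-T_*$. Hence $(Q_2-Q_1,\,T-T_*)$ is a nonzero solution on $(r_0,\infty)$ of a linear system with locally bounded coefficients and positive off-diagonal entries. Once it lies in the closed positive or negative quadrant, it lies in the corresponding open quadrant for all larger $r$. The claim follows because $p(r,Q^+)$ is nonincreasing in $Q$.

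(ii) At a point where $Q_1=\sqrt{r^2-c^2/\om^2}$ we have $Q_1'\le r(c_1-c)\le0$, while the square root has positive derivative. So $Q_1^+<\sqrt{r^2-c^2/\om^2}$ on $(r_1,r_2]$, and there $\om p(r,Q_1^+)>c$.
\end{proof}

We call a trajectory \emph{thick} in the first case of (i), and \emph{thin} in the second.

\begin{lemma}\label{lem:boundary}
There are $\om_0,\rho>0$, independent of $\mu$, with the following property. Put
\[
\cD:=\{(\om,r_0)\mid \om_0\le\om\le2a^2,\ \rho\le r_0\le a/\om\},\qquad R_0:=2a/\om_0+1.
\]
Then, for $r\ge R_0$:
\begin{itemize}
\item[(a)] on the sides $\om=2a^2$ and $r_0=a/\om$, we have $M_1<c_1-a\le0$;
\item[(b)] on the side $\om=\om_0$, either $M_1\ge a/2$ for all such $r$, or the trajectory is already thin; the former holds at $(\om_0,\rho)$;
\item[(c)] on the side $r_0=\rho$, the trajectory is already thick.
\end{itemize}
Consequently, $\xi\mapsto M(R)$ has degree $\pm1$ on $\cD$ for each $R\ge R_0$.
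\end{lemma}

\begin{proof}
(a) Apply Lemma~\ref{lem:cones}(ii) with $c=a$. If $r_0=a/\om$, take $r_1=r_0$. If $\om=2a^2$, take $r_1=2a/\om=1/a$; then $Q_1'\le ar$ gives $Q_1(r_1)\le r_1/2<\sqrt{r_1^2-a^2/\om^2}$.

(b) Consider any sequence of parameters with $\om\to0$, $\om r_0\to c_0\in[0,a]$ and $\mu\in(0,1]$. It suffices to show that, eventually, the first alternative holds if $c_0<a$ and the second holds if $c_0=a$.

Let $c_0<c<a$ and $r_1:=c/\om$. By \eqref{smallomega}, $Q_1'\ge r(a-c-o(1))$ on $[r_0,r_1]$. Thus $Q_1(r_1)$ is at least of order $\om^{-2}$, and exceeds $r_1$. While $r\ge r_1$ and $Q_1\ge r$, we have $p\le1/2$, so $M_1\ge a/2$ and $Q_1'=rM_1>1$. These inequalities therefore hold for all $r\ge r_1$.

Let $c_0=a$. By \eqref{smallomega} and Lemmas~\ref{lem:threshold} and~\ref{lem:tip}, the solution of \eqref{tip} converges to the rescaled finger on an interval reaching slightly beyond the point where it narrows. The truncation is inactive there, since $|X_i|\le1$. At the end of this interval $Q_2<Q_1$ and $c_2<c_1$. So the trajectory becomes thin at $r=r_0+O(1)<2a/\om$. This is the only place where {\bf(H2)} is used.

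(c) With $\om_0$ now fixed, choose $\Lambda>1$ such that $2\arccos(1/\Lambda)>\om T_*(\om)$ on $[\om_0,2a^2]$. This is possible by Lemma~\ref{lem:kinetics}. For $r\le\Lambda r_0$ and $r_0\to0$ we have $Q_i=(-1)^ir_0+O(r^2-r_0^2)$, and hence $r^2-Q_i^2=(r^2-r_0^2)(1+O(r_0))$. Thus the truncation is inactive, $Q_2>Q_1$, and
\[
\om T(\Lambda r_0)\to\int_1^\Lambda\frac{2\,ds}{s\sqrt{s^2-1}}=2\arccos\frac1\Lambda
\]
uniformly in $\om$. So (c) holds for small $\rho$.

Finally, $M(R)$ avoids the ray $\{M_1=0,\ M_2\ge0\}$ on the side $\om=\om_0$. It avoids the ray $\{M_1=0,\ M_2\le0\}$ on the rest of $\p\cD$. At the two common end points of these arcs, $M_1$ has opposite signs. Hence the winding number is $\pm1$.
\end{proof}

Let $\sigma_0$ be given by Lemma~\ref{lem:tip}, uniformly for $\xi\in\cD$. We now fix $\mu\in(0,1]$ such that $\mu^2\le2\rho\sigma_0$ and $\om\mu<c_*(\om)$ on $[\om_0,2a^2]$. For $R\in[R_0,\infty]$, let $Z_R$ be the set of $\xi\in\cD$ with $M(R)=0$. For $R=\infty$ this means that $M(r)\to0$ as $r\to\infty$.

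\begin{lemma}\label{lem:apriori}
Let $R\in[R_0,\infty]$ and $\xi\in Z_R$. Then $\xi\notin\p\cD$. Up to $r=R$, the function $T$ is strictly increasing, $T\le T_*$, and the truncation is inactive. Moreover, with $C$ independent of $R$ and $\xi$,
\begin{equation}\label{decay}
|M_1|+|M_2|+|c_1-c_2|\le C/r\qquad\text{for }R_0\le r\le R.
\end{equation}
\end{lemma}

\begin{proof}
The trajectory cannot become thick or thin before $R$. Therefore $Q_2>Q_1$ and $T<T_*$ on $[r_0,R)$. So $T$ and $c_2$ strictly increase, and $c_1$ strictly decreases. Together with Lemma~\ref{lem:boundary}, this shows $\xi\notin\p\cD$.

By Lemma~\ref{lem:cones}(ii) with $c=c_1(T(r_1))$, the condition $M_1(R)=0$ forces
\begin{equation}\label{front}
Q_1>\sqrt{r^2-c_1^2/\om^2}\qquad\text{whenever } c_1/\om\le r<R.
\end{equation}
In particular $\om r<c_1$, and so $Q_1'>0$, wherever $Q_1\le0$. Hence $-r_0\le Q_1<Q_2$.

Next we claim that
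\begin{equation}\label{back}
Q_2M_2\le1\qquad\text{whenever } Q_2>0,\ r<R.
\end{equation}
Where $Q_2>0$ we have $Q_2'=rM_2$ and $(r^2-Q_2^2)'=2r(1-Q_2M_2)$. For $\sigma\le\sigma_0$ the claim holds because $Q_2'<0$. For $\sigma\ge\sigma_0$ the second entry of $p$ is the constant $\mu/2$. If \eqref{back} fails at some point, then $Q_2$ increases and $p(r,Q_2)$ does not, so $M_2$ increases too. The failure then persists, which contradicts $M_2(R)=0$.

By \eqref{back}, $r^2-Q_2^2$ is nondecreasing where $Q_2>0$. Suppose $Q_2(r)>r_0$. The last $r'<r$ with $Q_2(r')=r_0$ has $\sigma\ge\sigma_0$, so $r^2-Q_2^2\ge r'^2-r_0^2\ge\mu^2$. Since $|Q_i|\le\max\{r_0,Q_2\}$, we obtain $r^2-Q_i^2\ge\min\{r^2-r_0^2,\mu^2\}$ in all cases. Thus the truncation is inactive.

On $[R_0,R)$, \eqref{front} gives $r/2\le Q_1<Q_2$ and $P_2<P_1\le a/\om$. Hence $D:=Q_2-Q_1$ is positive and $P_1-P_2\le CT'$. We integrate the identity
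\[
c_1-c_2=\om(P_1-P_2)-D'/r
\]
from $R_0$ to $r$, the last term by parts. Since $c_1-c_2$ is positive and decreasing, we get $(r-R_0)(c_1-c_2)(r)\le CT_*+D(R_0)/R_0\le C$. Finally, \eqref{front}, \eqref{back} and $P_2<P_1$ give $0\le M_1\le M_2+c_1-c_2$ and $M_2\le2/r$. This proves \eqref{decay}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:shoot}]
The forcing destroys the monotonicity used above. For large $r$ we use a Wa\.zewski block instead. Fix $\eta>0$ with $8\eta<\min\{c_*,a-c_*\}$ on $[\om_0,2a^2]$. The block is defined, for $r\ge R_0$, by
\[
|M_1|\le\eta,\qquad|M_2|\le\eta,\qquad|c_1-c_2|\le3\eta.
\]
Since $c_*$ lies between $c_1$ and $c_2$, in the block we have $c_*/2<\om p(r,Q_i^+)<a$. So there $Q_i\ge r/2$, the truncation is inactive, $0<T<T^\sharp$ and $|T'|\le C$. Using $Q_i/(rP_i)=(P_i^{-2}-r^{-2})^{1/2}$, we find from \eqref{ODE} that
\begin{equation}\label{block}
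M_i'=\frac{\om rQ_i}{P_i}(M_i+E_i)+O(r),\qquad \frac{d}{dr}(c_1-c_2)=-A(r)\,(c_1-c_2-M_1+M_2),
\end{equation}
where $C^{-1}\le A\le C$. Let $\delta\le\eta/2$. Choose $R_1\ge R_0$ so large that, for $r\ge R_1$, the right side of \eqref{decay} is less than $\eta$, and $M_iM_i'>0$ on the face $|M_i|=\eta$. On the faces $|c_1-c_2|=3\eta$ the vector field points strictly inward.

The set $Z:=\bigcup_{R_1\le R\le\infty}Z_R$ is compact, because \eqref{decay} passes to limits. By Lemma~\ref{lem:apriori} it lies in the interior of $\cD$, and its trajectories have the following property:
\begin{itemize}
\item[$(*)$] the truncation is inactive and $0<T<T^\sharp$ on $(r_0,R_1]$, and at $r=R_1$ the trajectory is in the interior of the block.
\end{itemize}
By Lemma~\ref{lem:tip} and continuous dependence, there are an open set $\cN$ with $Z\subset\cN\Subset\operatorname{int}\cD$ and $\delta>0$ such that $(*)$ holds for all $(E,\xi)\in\cK\times\overline\cN$, and \eqref{bounds} holds uniformly on $[r_0,R_1]$.

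For such $(E,\xi)$, let $r_e\in(R_1,\infty]$ be the first radius beyond $R_1$ at which $\max_i|M_i|=\eta$. The trajectory stays in the block up to $r_e$. If $r_e<\infty$, it leaves transversally. Hence $r_e$ is continuous, and so is
\[
\cM_R(E,\xi):=\frac{M(r)}{r}\Big|_{r=\min\{R,r_e\}},\qquad (R,E,\xi)\in[R_1,\infty]\times\cK\times\overline\cN,
\]
where the value at $r=\infty$ is $0$. We set $\cM:=\cM_\infty$. Then $\Sigma=\{r_e=\infty\}$.

If $r_e=\infty$, the first equation of \eqref{block} gives $\limsup|M_i|\le\|E\|_\infty$, since otherwise $|M_i|$ would grow until it reached $\eta$. The second then gives $\limsup|c_1-c_2|\le2\|E\|_\infty$. This proves \eqref{bounds} and \eqref{limits}. It also shows that all zeros of $\cM_R(0,\cdot)$ lie in $Z$, for every $R\in[R_1,\infty]$. The last claim of (ii) now follows from Lemma~\ref{lem:apriori}. By homotopy in $R$, excision and Lemma~\ref{lem:boundary},
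\[
\deg(\cM(0,\cdot),\cN,0)=\deg(M(R_1),\operatorname{int}\cD,0)=\pm1.
\]
Since $\p\cN$ is compact, $\cM\ne0$ on $\cK\times\p\cN$ after decreasing $\delta$.
\end{proof}

For $(E,\xi)\in\Sigma$, define $\theta_i(r):=-\int_{r_0}^rQ_i/(sP_i)\,ds$, define $\Omega$ by \eqref{Omega}, and put $\Gamma:=\p\Omega$. At the tip, the front and the back leave in opposite directions, with the same normal $-e_r$ and the same curvature $a+E_1(0)$. So $\Gamma$ is $C^2$, and $\Omega$ is an $m$-armed spiral domain.

For a bounded Borel function $u$ on $\R^2$, let $\cV[u](x)$ be the value at $t=0$ of the periodic solution of $v'=g(u(\cR_{-\om t}x),v)$. Thus $v=\cV[u]$ solves $\om\p_\theta v+g(u,v)=0$. We put $v^0:=\cV[\one_\Omega]$. Then $0\le v^0\le2v_*$, and \eqref{forced} holds with $v=v^0$. Let $d$ be the signed distance to $\Gamma$, negative in $\Omega$. The next lemma is proved in the Appendix.

\begin{lemma}\label{lem:geometry}
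The following hold uniformly for $(E,\xi)\in\Sigma$.
\begin{itemize}
\item[(i)] There is $d_0>0$ such that, in $\{|d|<d_0\}$, the nearest point $\Pi(x)\in\Gamma$ is unique and $d$ is $C^2$ with bounded Hessian. There $\Delta d=\kappa\circ\Pi+O(d)$ and $\om\p_\theta d=V\circ\Pi$. Also $|\p_\theta d|\le C$ a.e.\ in $\R^2$.
\item[(ii)] $v^0$ is uniformly continuous on $\R^2$.
\item[(iii)] For $s\le1$, the set $\{|d|\le s\}$ has angular measure at most $C\sqrt s$ on every circle about the origin.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:interface}]
By Proposition~\ref{prop:shoot}(i), there is $\xi$ with $(0,\xi)\in\Sigma$. Then $(\Omega,\om,v^0)$ is a spiral of \eqref{RI}. The remaining claims follow from Proposition~\ref{prop:shoot}(ii).
\end{proof}

\section{Spiral waves of the reaction-diffusion system}\label{sec:RD}

In the first subsection we construct a rotating solution of \eqref{RD}. In the second we show that it is asymptotic to a wave train and finish the proof of Theorem~\ref{thm:RD}. Unless stated otherwise, constants $C$ do not depend on $\ep$, and $o(1)$ refers to $\ep\to0$. Both are uniform for $(E,\xi)\in\Sigma$.

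\subsection{The existence of rotating solutions}

We must solve
\begin{equation}\label{rot}
S[u]:=\ep^2(\Delta+\om\p_\theta)u+f_\ep(u)-\ep\beta\cV[u]=0\qquad\text{in }\R^2.
\end{equation}
The profile $q$ satisfies
\begin{equation}\label{profile}
q''+f_0(q)=0,\qquad f_\ep(q)=f_0(q)-\ep aq',\qquad \int_\R(bq'+\beta)q'\,dz=0,
\end{equation}
because $q'=-q(1-q)/\sqrt2$ and $\int q'^2=1/(6\sqrt2)$. Fix $\chi\in C_c^\infty((-d_0,d_0))$ equal to $1$ near $0$. For $(E,\xi)\in\Sigma$, put
\[
U:=\chi(d)q(d/\ep)+(1-\chi(d))\one_\Omega,\qquad \zeta:=\chi(d)q'(d/\ep).
\]
Let $C_b$ be the space of bounded continuous functions on $\R^2$. Recall that $E$ defines the function $e$ on $\Gamma$.

\begin{proposition}\label{prop:glue}
There is $C_0$ such that, for small $\ep$ and every $(E,\xi)\in\Sigma$, the equation
\begin{equation}\label{modified}
S[U+\ep\phi]=\ep\,\zeta\cdot(e-\phi)\circ\Pi
\end{equation}
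has a unique distributional solution $\phi\in C_b$ with $\|\phi\|_\infty\le C_0$. It is of class $C^1$, $|\nabla\phi|\le C/\ep$, and $\sup_\Gamma|\phi|=o(1)$.
\end{proposition}

Given this, it will only remain to arrange $\phi=e$ on $\Gamma$. The linear part of \eqref{modified} is
\[
\cL\phi:=\ep^2(\Delta+\om\p_\theta)\phi+f_0'(U)\phi+\zeta\cdot\phi\circ\Pi.
\]
Its last term damps the translation mode of the layer, as the next lemma shows.

\begin{lemma}\label{lem:liouville}
Let $\lambda\ge0$ and $A,Y\in\R$. Let $\Phi(z,z',t)$ be a bounded continuous solution on $\R^2\times\R$ of
\begin{equation}\label{model}
\Phi_t=\Delta\Phi+\big(f_0'(q(z))-\lambda\big)\Phi+q'(z)\Phi(0,z',t)-Aq'(z)-\beta Y.
\end{equation}
If $A=Y=0$, then $\Phi\equiv0$. If $\lambda=0$, then $\Phi(0,z',t)\equiv A-bY$.
\end{lemma}

\begin{proof}
Let $L:=\p_z^2+f_0'(q)$, so that $Lq'=0$. We use the linear stability of the bistable front \cite[Section 5.4]{Henry}: $\|e^{tL}\psi\|_\infty\le Ce^{-t/C}\|\psi\|_\infty$ for bounded uniformly continuous $\psi$ with $\int\psi q'\,dz=0$.

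Let $A=Y=0$. Write $\Phi=\psi(z',t)q'+\Phi^\perp$ with $\int\Phi^\perp q'\,dz=0$. Then $\Phi^\perp$ is a bounded solution of $\Phi^\perp_t=(\p_{z'}^2+L-\lambda)\Phi^\perp$ for all $t\in\R$, so it vanishes. Hence $\psi_t=\psi_{z'z'}+(q'(0)-\lambda)\psi$. Since $q'(0)<0$, also $\psi=0$.

Let $\lambda=0$. By \eqref{profile}, the function $\Psi:=-\int_0^\infty e^{tL}(bq'+\beta)\,dt$ is bounded and $L\Psi=bq'+\beta$. Adding a multiple of $q'$, we may assume $\Psi(0)=0$. Then $Y\Psi+(A-bY)q'/q'(0)$ solves \eqref{model}. By the first part it equals $\Phi$.
\end{proof}

\begin{lemma}\label{lem:linear}
For small $\ep$ and $J\in C_b$, the equation $\cL\phi=J$ has a unique solution $\phi\in C_b$. It is of class $C^1$, and $\|\phi\|_\infty+\ep\|\nabla\phi\|_\infty\le C\|J\|_\infty$.
\end{lemma}

\begin{proof}
For $\lambda>0$, the unique bounded solution of $\lambda\phi-\ep^2(\Delta+\om\p_\theta)\phi=J$ is
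\[
\phi(x)=\int_0^\infty e^{-\lambda t}\big(e^{\ep^2t\Delta}J\big)(\cR_{\ep^2\om t}x)\,dt.
\]
It satisfies $\lambda\|\phi\|_\infty+\ep\sqrt\lambda\|\nabla\phi\|_\infty\le C\|J\|_\infty$. The other terms of $\cL$ are uniformly bounded operators on $C_b$. Hence $\cL-\lambda_0$ is invertible for a fixed large $\lambda_0$, and the gradient bound follows from the bound on $\|\phi\|_\infty$. By the method of continuity, it suffices to prove $\|\phi\|_\infty\le C\|(\cL-\lambda)\phi\|_\infty$ for $\lambda\in[0,\lambda_0]$.

Suppose this fails. Then there are $\ep_n\to0$, points of $\Sigma$, $\lambda_n\to\lambda$, and $\phi_n$, $x_n$ such that $\|\phi_n\|_\infty=1$, $|\phi_n(x_n)|\ge1/2$ and $(\cL-\lambda_n)\phi_n\to0$ uniformly. We return to the laboratory frame and rescale:
\begin{equation}\label{blowup}
\Phi_n(y,t):=\phi_n(x),\qquad D_n(y,t):=\frac{d(x)}{\ep_n},\qquad\text{where } x=\cR_{-\ep_n^2\om t}(x_n+\ep_ny).
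\end{equation}
Then $\ep_n^2(\Delta+\om\p_\theta)\phi_n$ becomes $\Delta\Phi_n-\p_t\Phi_n$, which is therefore bounded. By interior parabolic estimates, a subsequence of $\Phi_n$ converges locally uniformly to a bounded function $\Phi\not\equiv0$. By Lemma~\ref{lem:geometry}(i), $|\nabla D_n|\le1$ and $|\p_tD_n|\le C\ep_n$.

If $|D_n(0,0)|\to\infty$, then $\Phi_t=\Delta\Phi-(\frac12+\lambda)\Phi$, so $\Phi\equiv0$. Otherwise we may assume that $D_n(0,0)$ is bounded, and then $|\nabla^2D_n|\le C\ep_n$ on compact sets. After a subsequence and a rigid motion of $y=(z,z')$, we have $D_n\to z$ and $\nabla D_n\to(1,0)$ locally uniformly. Hence
\[
\phi_n(\Pi(x))=\Phi_n(y-D_n\nabla D_n,\,t)\to\Phi(0,z',t).
\]
So $\Phi$ solves \eqref{model} with $A=Y=0$, and again $\Phi\equiv0$. Both cases are contradictory.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:glue}]
By \eqref{profile}, Lemma~\ref{lem:geometry}(i), \eqref{forced} and the exponential decay of $q'$,
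\begin{align*}
\ep^2(\Delta+\om\p_\theta)U+f_\ep(U)&=\ep\,\zeta\cdot(\kappa+V-a)\circ\Pi+O(\ep^2)\\
&=\ep\,\zeta\cdot(e-bv^0)\circ\Pi+O(\ep^2)
\end{align*}
uniformly in $\R^2$. Lemma~\ref{lem:geometry}(ii) gives $\zeta\cdot(v^0\circ\Pi-v^0)=o(1)$. Lemma~\ref{lem:geometry}(iii) and \eqref{L1} give $\cV[U]-v^0=o(1)$. By \eqref{L1}, $\cV$ is Lipschitz on $C_b$. Therefore the terms containing $e$ cancel in \eqref{modified}, which takes the form
\begin{equation}\label{phieq}
\cL\phi=(b\zeta+\beta)v^0+J_\ep(\phi).
\end{equation}
On each bounded subset of $C_b$, the map $J_\ep$ has size $o(1)$ and Lipschitz constant $O(\ep)$. Lemma~\ref{lem:linear} and the contraction principle give existence, uniqueness and the gradient bound.

Now take any $\ep_n\to0$, points of $\Sigma$, and $x_n\in\Gamma$, and rescale as in \eqref{blowup}. Since $v^0$ is uniformly continuous and $\p_\theta v^0$ is bounded, the rescaled $v^0$ converges along a subsequence to a constant $Y$. By \eqref{phieq}, the limit $\Phi$ solves \eqref{model} with $\lambda=0$ and $A=bY$. Lemma~\ref{lem:liouville} gives $\phi_n(x_n)\to0$.
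\end{proof}

\begin{proposition}\label{prop:exist}
For small $\ep$ there is $(E,\xi)\in\Sigma$, with $\|E\|_\infty=o(1)$, such that $u=U+\ep\phi$ solves \eqref{rot}. With $v:=\cV[u]$, the pair $(u,v)(\cR_{-\om t}x)$ is a smooth solution of \eqref{RD}. It is $\tau$-periodic in $t$, and for fixed $\ep$ each of its derivatives in $(x,t)$ is bounded.
\end{proposition}

\begin{proof}
By uniqueness, $\phi$ is invariant under $\cR_{2\pi/m}$. Let $\cF(E,\xi)$ be the pair formed by $\phi$ along the front and $-\phi$ along the back, as functions of $\sigma$. For small $\ep$, Proposition~\ref{prop:glue} shows that $\cF$ maps $\Sigma$ into $\cK$. Fix such an $\ep$.

By the gradient bound and \eqref{bounds}, the range of $\cF$ is locally equicontinuous, hence relatively compact. The map $\cF$ is also continuous. Indeed, if $(E_n,\xi_n)$ converges in $\Sigma$, then $U$ and $\zeta$ converge locally uniformly, and so do $\Pi$ and $e\circ\Pi$ in $\{|d|<d_0\}$. Every locally uniform limit point of $\phi_n$ then solves the limiting equation \eqref{modified}, whose solution is unique.

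We regard $\cK$ as a closed convex subset of the Banach space $\mathcal X$ of continuous $E$ with $E_1(0)=-E_2(0)$ and finite norm $\max_i\sup e^{-\sigma}|E_i|$. This norm induces the given topology on $\cK$. By Dugundji's theorem \cite[Theorem 7.2]{Deimling}, $\cF$ extends from the closed set $\Sigma$ to a continuous map on $\mathcal X\times\overline\cN$ with values in the convex hull of its range. We extend $\cM$ by truncating $E_i$ at $\pm\delta$. Then
\[
(E,\xi)\mapsto\big(E-s\cF(E,\xi),\ \cM(E,\xi)\big),\qquad 0\le s\le1,
\]
is a homotopy of compact perturbations of the identity. Its zeros have $E\in\cK$, so by Proposition~\ref{prop:shoot}(i) none lies on the boundary of $\{\|E\|_{\mathcal X}<2\delta\}\times\cN$. At $s=0$ its Leray--Schauder degree is $\deg(\cM(0,\cdot),\cN,0)=\pm1$. Hence there is a zero at $s=1$.

This zero lies in $\Sigma$, where $\cF$ is the original map. So $\phi=e$ on $\Gamma$, and \eqref{modified} becomes \eqref{rot}. Since $v=v^0+o(1)$, the modification of $h$ plays no role. In the laboratory frame, $u$ solves a heat equation with bounded right side. Since $\inf h'>0$, bounds on the $x$-derivatives of $u$ pass to $v$ through $v_t=g(u,v)$. The regularity claims follow by iterating the Schauder estimates.
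\end{proof}

\subsection{The convergence to a wave train}

Let $\cW_\ep$ be the set of $C^\infty_{\rm loc}$ limits of translates, by $(r_n,0)$ with $r_n\to\infty$, of the time-dependent solution in Proposition~\ref{prop:exist}. As the limit set of a precompact continuous path, $\cW_\ep$ is nonempty, compact and connected. Since $\p_\theta(u,v)=-\p_t(u,v)/\om$ is bounded, its elements do not depend on the second space variable. They are $\tau$-periodic solutions $(u,v)(x,t)$ of \eqref{RD} with $x\in\R$.

\begin{proposition}\label{prop:train}
For small $\ep$, the set $\cW_\ep$ consists of the translates of a single wave train. Its speed is $c_*+o(1)$.
\end{proposition}

We first describe an element of $\cW_\ep$. By \eqref{bounds}, $\nu=\pm e_r+O(1/r)$ on $\Gamma$. The curve $\cR_{\om t}\Gamma$ moves along each ray with speed $-\om/\theta_i'=\om rP_i/Q_i$. Passing to the limit, we obtain Lipschitz functions $x_j(t)<x_{j+1}(t)$, $j\in\mathbb Z$, with $x_{j+2}(t)=x_j(t+\tau)$. The excited set is $\Omega(t)=\bigcup_j(x_{2j-1}(t),x_{2j}(t))$, so even indices are fronts. By \eqref{limits}, $x_j'=c_*+o(1)$, and each point is excited for a time $T_*+o(1)$ in each period. In particular, $3\ell\le x_{j+1}-x_j\le C$ for a fixed $\ell>0$. If $d$ now denotes the signed distance to $\p\Omega(t)$, Proposition~\ref{prop:glue} gives
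\begin{equation}\label{structure}
|u-q(d/\ep)|+|\ep u_x-d_x\,q'(d/\ep)|\le C\ep.
\end{equation}
The linearization of \eqref{RD} at $(u,v)$ is
\begin{equation}\label{lin}
\cP w:=\ep^2(w_t-w_{xx})-f_\ep'(u)w=-\ep\beta y,\qquad y_t=g_1w-h'(v)y.
\end{equation}

\begin{lemma}\label{lem:rigid}
Let $\ep$ be small and $(u,v)\in\cW_\ep$. Every classical solution $(w,y)$ of \eqref{lin} that is $\tau$-periodic in $t$ and grows at most linearly in $x$ is a constant multiple of $(u_x,v_x)$.
\end{lemma}

\begin{proof}
{\bf Step 1: bounds for $(u_x,v_x)$.} This pair solves \eqref{lin}. By \eqref{structure}, $\int_0^\tau|u_x|\,dt\le C$ for each $x$. Hence $|v_x|\le C$ and $\cP u_x=O(\ep)$. At any fixed distance from the interfaces, $|u_x|\le C$ and $f_\ep'(u)\le-1/4$ for small $\ep$. The comparison principle and the interior gradient estimate at scale $\ep$ then give, for each fixed $s>0$ and small $\ep$,
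\begin{equation}\label{outer}
|u_x|\le C\ep,\qquad|u_{xx}|\le C\qquad\text{where }|d|\ge s.
\end{equation}

{\bf Step 2: decomposition.} Define $H_j(t)$ by
\[
\ep H_j'=-(-1)^j\,(w-H_ju_x)(x_j(t),t).
\]
By \eqref{structure}, $(-1)^ju_x(x_j(t),t)\le-1/(C\ep)$. So this equation has a unique solution on $\R$ of at most linear growth, and $H_{j+2}(t)=H_j(t+\tau)$. Take a smooth $\chi_1$ with $\chi_1=0$ on $(-\infty,\ell]$ and $\chi_1=1$ on $[2\ell,\infty)$. Set
\begin{gather*}
H:=H_j+(H_{j+1}-H_j)\chi_1(x-x_j)\quad\text{for }x_j\le x\le x_{j+1},\\
W:=(w-Hu_x)/\ep,\qquad Y:=y-Hv_x.
\end{gather*}
These three functions are $\tau$-periodic, and
\begin{align}
\cP W&=-\beta Y-\ep H_tu_x+\ep(H_{xx}u_x+2H_xu_{xx}),\label{Weq}\\
Y_t&=-h'(v)Y-H_tv_x+\ep g_1W,\label{Yeq}\\
H_j'&=-(-1)^jW(x_j(t),t).\label{Heq}
\end{align}
Put $\Lambda:=(c_2'-c_1')(T_*)/c_*^2>0$, and fix $\lambda>0$ smaller than the minimum of $\Lambda$ over $[\om_0,2a^2]$. The number
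\[
N:=\sup_{x,t}e^{-\lambda|x|}|W|+\sup_{j,t}e^{-\lambda|x_j(t)|}|H_{j+1}(t)-H_j(t)|
\]
is finite. If $N=0$, then $W=0$, $H$ is constant and $Y=0$, which is the assertion.

Suppose that $N>0$ along a sequence $\ep\to0$. Choose a point $(\bar x,\bar t)$ at which one of the two weighted quantities is at least $N/3$. Move this point to the origin, shift the indices by an even integer so that $x_0(0)$ is bounded, and divide $(w,y)$ by $Ne^{\lambda|\bar x|}$. Subtracting a multiple of $(u_x,v_x)$, we may also assume $H_0(0)=0$. By \eqref{Heq} and \eqref{Yeq},
\begin{equation}\label{growth}
|W|+|H_t|+|H_x|+|H_{xx}|+|Y|\le Ce^{\lambda|x|}.
\end{equation}
Moreover, either $|W(0,0)|\ge1/3$, or $|H_{j+1}(0)-H_j(0)|\ge1/3$ for some bounded index $j$.

{\bf Step 3: the limit.} Along a subsequence, $\om$ converges, the $x_j$ converge to lines of slope $c:=c_*(\om)$, and $H_j$ and $H$ converge locally uniformly. By \eqref{L1}, $v$ converges to the periodic solution $v^0$ of $v^0_t=g(\one_\Omega,v^0)$, where $\Omega$ is bounded by these lines. We keep the same letters for the limits.

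Evaluate all functions along a convergent sequence of positions, with limit $x$. By \eqref{structure} and \eqref{outer}, the measures $u_x\,dt$ concentrate at the two switching times of each period and converge to $-c^{-1}\p_t\one_\Omega$. By the second equation of \eqref{lin}, $v_x\to-v^0_t/c$ in $L^1_{\rm loc}(dt)$. Also, $H_t$ converges weakly$^*$ in $L^\infty(dt)$. It follows from \eqref{Yeq} that $Y$ converges, locally uniformly in $(x,t)$, to the periodic solution of
\begin{equation}\label{Ylimit}
Y_t=-h'(v^0)Y+H_tv^0_t/c.
\end{equation}

Next we rescale \eqref{Weq} by $(\ep,\ep^2)$ around a convergent sequence of points. Within distance $\ell$ of $x_j$, by \eqref{structure} and \eqref{Heq}, its right side is $-\beta Y+q'(d/\ep)W(x_j(t),t)+O(\ep)$. Elsewhere it is $-\beta Y+O(\ep)$, by \eqref{outer}. So a limit $\Phi$ of the rescaled $W$ is bounded, and one of two cases occurs:
\begin{itemize}
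\item[(1)] $d/\ep$ stays bounded, and $\Phi$ solves \eqref{model} with $\lambda=A=0$;
\item[(2)] $|d|/\ep\to\infty$, and $\Phi_t=\Phi_{zz}-\Phi/2-\beta Y$.
\end{itemize}
In both cases $Y$ is evaluated at the limit point. By Lemma~\ref{lem:liouville}, $W(x_j(t),t)\to-bY(x_j(t),t)$. Thus \eqref{Heq} gives in the limit
\begin{equation}\label{Hlimit}
H_j'=(-1)^j\,b\,Y(x_j(t),t).
\end{equation}

{\bf Step 4: the limit is trivial.} Let $t_1(x)$ be the time at which the front $x_0$ reaches $x$, and let $t_2(x):=t_1(x)+T_*$. Put $s_i(x):=H(x,t_i(x))/c$. We have $(v_t^0)_t=-h'(v^0)v^0_t+g_1(\delta_{t_1}-\delta_{t_2})$. With $y_T$ from the proof of Lemma~\ref{lem:kinetics}, the periodic solution of \eqref{Ylimit} is therefore
\[
Y=(H/c-s_1)\,v^0_t+(s_2-s_1)\,y_{T_*}(t-t_1).
\]
By \eqref{cprime}, $bY(x,t_i(x))=(-1)^ic_i'(T_*)(s_2-s_1)$. Hence \eqref{Hlimit} becomes
\[
c^2s_i'=-c_i'(T_*)(s_2-s_1)\quad(i=1,2),\qquad\text{so}\quad (s_2-s_1)'=-\Lambda(s_2-s_1).
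\]
By \eqref{growth}, $|s_2-s_1|\le Ce^{\lambda|x|}$ on $\R$, and $\lambda<\Lambda$. So $s_1=s_2$ is constant. Then all $H_j$ equal the same constant, and $Y=0$. In both cases (1) and (2) we now get $\Phi=0$, so $W(0,0)\to0$. This contradicts the normalization in Step 2.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:train}]
Let $(u,v)\in\cW_\ep$. Lemma~\ref{lem:rigid} gives $(u_t,v_t)=-c(u_x,v_x)$ for a constant $c$. Thus $u(x_0(0)+ct,t)=1/2+O(\ep)$ for all $t$. By \eqref{structure}, $x_0(0)+ct$ stays close to $x_0(t)$, so $c=c_*+o(1)$. Hence $(u,v)=\mathbf u(kx-\om t)$, where $k=\om/c$ and $\mathbf u$ is $2\pi/m$-periodic. By \eqref{structure}, the first component of $\mathbf u$ takes the value $1/2$ exactly twice per period, with nonzero derivative. So $2\pi/m$ is the least period.

Suppose that $\cW_\ep$ contains infinitely many wave trains, no two of which are translates. By compactness, there is a sequence $(k_n,\mathbf u_n)\to(k,\mathbf u)$ in which no term is a translate of the limit. After small translations, $\mathbf u_n-\mathbf u$ is orthogonal to $\mathbf u'$ in $L^2(0,2\pi/m)$. Divide $(k_n-k,\mathbf u_n-\mathbf u)$ by $|k_n-k|+\|\mathbf u_n-\mathbf u\|_\infty$. The profiles solve a regular system of ordinary differential equations, so a subsequence converges smoothly to some $(\dot k,\dot{\mathbf u})\ne0$ with $\dot{\mathbf u}\perp\mathbf u'$. Then
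\[
\dot{\mathbf u}(kx-\om t)+\dot k\,x\,\mathbf u'(kx-\om t)
\]
solves \eqref{lin}. By Lemma~\ref{lem:rigid}, $\dot k=0$ and $\dot{\mathbf u}$ is a multiple of $\mathbf u'$, which is a contradiction. So $\cW_\ep$ is a finite union of disjoint compact translation orbits. Being connected, it is a single orbit.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:RD}]
Let $(u,v)$ be given by Proposition~\ref{prop:exist}. By Proposition~\ref{prop:glue}, $u=q(d/\ep)+O(\ep)$. So $u=1/2$ only where $|d|\le C\ep^2$, and there $\nabla u\cdot\nabla d=q'(0)/\ep+O(1)<0$. Hence $\{u=1/2\}$ is a normal graph over $\Gamma$. This proves (i).

Let $\mathbf u=(u_\infty,v_\infty)$ and $k$ be given by Proposition~\ref{prop:train}, normalized by $u_\infty(0)=1/2$ and $u_\infty'(0)<0$. Along the part of $\{u=1/2\}$ that follows the front, we have $u_\theta\to u_\infty'(0)$ and $u_r\to ku_\infty'(0)$ as $r\to\infty$. For large $r$ this part is therefore a graph $\theta=-\vartheta(r)$, and $\vartheta'=u_r/u_\theta\to k$.

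Every sequence $r_n\to\infty$ has a subsequence along which $(u,v)(r_n,\theta-\vartheta(r_n))$ converges in $C^1$ to a translate of $\mathbf u$. The first component of the limit equals $1/2$ and is decreasing at $\theta=0$, so the limit is $\mathbf u$ itself. Thus $(u,v)$ is an $m$-armed Archimedean spiral wave.

Finally, $\|E\|_\infty\to0$ as $\ep\to0$. Along a subsequence, $(E,\xi)$ converges to a point $(0,\xi^0)\in\Sigma$. Assertion (ii) follows from the continuous dependence in Proposition~\ref{prop:shoot}(ii), from $v=v^0+o(1)$, and from Proposition~\ref{prop:train}.
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:tip}]
Here a prime denotes $d/d\sigma$. Let $\sigma_0\le1/(4a)$. Consider the $C^1$ pairs $X=(X_1,X_2)$ on $[0,\sigma_0]$ with $X(0)=(-1,1)$ and $X_1',-X_2'\in[a/2,2a]$, with the distance $\|X'-\bar X'\|_\infty$. For such a pair, $1/2\le|X_i|\le1$ and $a\sigma/2\le S_i^2\le C\sigma$. The second equation of \eqref{tip} defines $T$, and $C^{-1}\sqrt\sigma\le T\le C\sqrt\sigma$. The first equation then defines a new pair with derivatives $\pm a+E_i+O(\sqrt\sigma)$. It belongs to the same set if $\sigma_0$ is small.

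For two pairs at distance $D$, we get successively
\[
|X_i-\bar X_i|\le D\sigma,\quad |S_i-\bar S_i|\le CD\sqrt\sigma,\quad \Big|\frac{X_i}{S_i}-\frac{\bar X_i}{\bar S_i}\Big|\le\frac{CD}{\sqrt\sigma},\quad |T-\bar T|\le CD\sqrt\sigma.
\]
So the map is a contraction with constant $C\sqrt{\sigma_0}$, and it depends continuously on the data. Any solution satisfies the defining inequalities of our set near $\sigma=0$, which gives uniqueness.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:threshold}]
Lemma~\ref{lem:tip}, with $a$ replaced by $1$, applies to \eqref{finger} for any Lipschitz $F$ with $F(0)=0$. The function $X_1$ does not depend on $F$; it is increasing and negative.

Suppose that $F$ is nondecreasing and that the finger first narrows at $\sigma_1$. Then $(X_2-X_1)'=F(T)-2\le0$ at $\sigma_1$. Equality would give $X_1\equiv X_2$ by backward uniqueness. So the crossing is transversal. Since $T$ increases up to $\sigma_1$, we have $F(T)<2$ on $[0,\sigma_1]$. By transversality, narrowing persists under small changes of $F$.

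Let $\bar F\le F$, and denote the corresponding solution by bars. Subtract a small constant $s>0$ from the right side of the equation for $\bar X_2$. Then $\bar X_2<X_2$ for small $\sigma>0$, and $\bar T<T$ as long as this lasts. At a first point of contact we would have $(\bar X_2-X_2)'\le-s$, which is impossible. Letting $s\to0$ gives $\bar X_2\le X_2$. Thus $\bar X_2$ stays between $X_1$ and $X_2$ until it meets $X_1$, and the finger for $\bar F$ narrows too.

The function $F=(b/a)G(\cdot/a^2)$ decreases with $a$, so the set of $a$ for which the finger narrows has the form $(a_c,\infty)$. For $F=0$ the finger narrows, since $X_2'\le-1$. Hence $B_c>0$. From $G(T)\le g_1T$ we get $a_c^3\le bg_1/B_c$. Finally, if the finger narrows and $F\ge0$, then $|X_i'|\le2$ on $[0,\sigma_1]$. So $\sigma_1>1/4$, $T'\ge1$ on $(0,1/4]$, and $F(1/4)<2$. This shows $a_c>0$ and $B_c<\infty$.
\end{proof}

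\begin{proof}[Proof of Lemma~\ref{lem:geometry}]
By \eqref{ODE} and \eqref{bounds}, $\kappa$ and $V$ are bounded, $\theta_i'<0$ for $r\ge R_1$, and
\[
|\theta_i'|\le C\big(1+(r-r_0)^{-1/2}\big),\qquad C^{-1}\min\{1,\sqrt{r-r_0}\}\le\theta_1-\theta_2\le\frac{2\pi}m-C^{-1}.
\]
Put $\theta_i:=0$ for $r\le r_0$. Then $|\theta_i(r)-\theta_i(r')|\le C|r-r'|^{1/2}$ for $|r-r'|\le1$. Since $r_0\ge\rho$, this gives (iii). With \eqref{L1}, it also gives a uniform modulus of continuity for $v^0$ in $r$. Since $|\p_\theta v^0|\le C$, and $v^0=0$ for $r\le r_0$, (ii) follows.

We turn to (i). The curvature is bounded, so a uniform tubular neighborhood exists if any two points of $\Gamma$ whose distance tends to zero are joined by an arc of $\Gamma$ whose length tends to zero. Here $(E,\xi)$ may vary with the points. Let $r,r'$ be their radii. Then $r-r'\to0$ and $\theta_i(r)-\theta_i(r')\to0$. By the bounds on $\theta_1-\theta_2$, along a subsequence the points either lie on the same front or back, or approach the same tip. If $r$ stays bounded, the bound on $\theta_i'$ shows that the arc is short. If $r\to\infty$, then $\theta_i$ is monotone between $r$ and $r'$. The length of the arc is then at most $|r-r'|+\max\{r,r'\}|\theta_i(r)-\theta_i(r')|$, which is bounded by a constant times the distance.

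In the tubular neighborhood, $d$ is $C^2$ with bounded Hessian and $\Delta d=\kappa/(1+\kappa d)$, where $\kappa$ is evaluated at $\Pi(x)$. At every point $x\in\R^2$ where $d$ is differentiable, we have $x=y+d\,\nu(y)$ and $\nabla d=\nu(y)$ for the nearest point $y\in\Gamma$. Hence $\om\p_\theta d=\om x^\perp\cdot\nu(y)=\om y^\perp\cdot\nu(y)=V(y)$, where $x^\perp:=\cR_{\pi/2}x$. This proves (i).
\end{proof}

\end{document}
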